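\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}\ }

\title[Blow-up rates for 3d cubic NLS]{Upper bounds on the blow-up rate for the 3d cubic nonlinear Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite time blow-up for $i\partial_tu+\Delta u+|u|^2u=0$ in $\R^3$, with arbitrary $H^1$ data. We prove that
$\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds\lesssim (T-t)^{1/8}$, which gains a power over the virial bound. As a consequence, $u(t)$ has a weak limit in $L^2$ at the blow-up time, and $|u(t)|^2$ converges to a measure $\mu$ at a H\"older rate. When $\mu$ consists of finitely many atoms and a density that is at most critically singular, we obtain the exponent $2/3$. This exponent is optimal, since contracting spheres attain it, and it was previously known for radial solutions. The main tool is a virial weight, defined by a projection in the convex order, that flattens the dense part of the solution onto curves.
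\end{abstract}

\maketitle

\section{Introduction}

Consider the focusing cubic nonlinear Schr\"odinger equation in three space dimensions,
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+|u|^2u=0 .
\end{equation}
If $u$ is a solution, then so is $u_\ell(t,x)=\ell u(\ell^2t,\ell x)$, and this rescaling preserves the $\dot H^{1/2}$ norm. The mass and the energy,
$$
M=\|u\|_{L^2}^2,\qquad E=\tfrac12\|\nabla u\|_{L^2}^2-\tfrac14\|u\|_{L^4}^4,
$$
do not depend on time.

Data in $H^1$ launch a unique solution on a maximal interval. If that interval ends at a finite time $T$, then $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1/4}$; see \cite{Caz}. Negative energy forces finite time blow-up. This was shown by Glassey \cite{G} for finite variance, by Ogawa--Tsutsumi \cite{OT} for radial data, and recently by Yang \cite{Y} for all $H^1$ data (see also Liu--Yang \cite{LY}).

Three kinds of singularity have received most of the attention. We compare them through the exponent $a$ in $\|\nabla u(t)\|_{L^2}\sim(T-t)^{-a}$. The self-similar collapse predicted by Zakharov \cite{Z} has $a=1/4$ and leaves behind a tail of size $|x|^{-1}$. A profile for it was constructed by Donninger--Sch\"orkhuber \cite{DS}. Holmer--Roudenko \cite{HR2} and Zwiers \cite{Zw} built axially symmetric solutions that concentrate on a circle, with $a=1/2$ up to a double logarithm. Finally, there are radial solutions whose mass sits on a sphere of radius comparable to $(T-t)^{1/3}$, with $a=2/3$. These were predicted in \cite{FGW,HR1} and constructed by Merle--Rapha\"el--Szeftel \cite{MRS} and Holmer--Perelman--Roudenko \cite{HPR}.

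It is natural to ask whether anything is faster than the contracting sphere. For \emph{radial} solutions the answer is no, on average in time: by \cite[Theorem 1.1]{MRS},
\begin{equation}\label{E:radial}
\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds\lesssim(T-t)^{2/3}.
\end{equation}
Without symmetry, the available estimate is the one obtained by integrating the virial identity for finite variance data (see \cite{Me,Caz}),
\begin{equation}\label{E:classical}
\int_0^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds<\infty .
\end{equation}
It permits every $a<1$, and to our knowledge it has not been improved by any power. The solutions of \cite{HR2,Zw} display the difficulty. A filament whose cross section is the two-dimensional ground state has a fixed mass per unit length and zero energy, however thin it is. The virial identity in the directions normal to it gives exactly zero.

For two measures of equal finite mass, let $W_2^2$ be the infimum of $\int|x-x'|^2\,d\pi$ over their couplings $\pi$. Our first result assumes neither symmetry nor decay.

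\begin{theorem}\label{T:main}
Let $u\in C([0,T);H^1(\R^3))$ solve \eqref{E:NLS}, with $T<\infty$. There is $C=C(M,E)$ such that the following hold for $0<T-t\le\frac13\min(T,1)$.
\begin{enumerate}
\item \emph{Rate of growth}. We have
\begin{equation}\label{E:main}
\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds\le C(T-t)^{1/8}.
\end{equation}
In particular, $\liminf_{t\uparrow T}(T-t)^{15/16}\|\nabla u(t)\|_{L^2}<\infty$, and $\|\nabla u\|_{L^2}$ belongs to $L^q(0,T)$ for all $q<16/15$.
\item \emph{Terminal distribution of mass}. There is a measure $\mu$ of mass $M$ with
$$
W_2(|u(t)|^2,\mu)\le C(T-t)^{1/8}.
$$
\item \emph{Blow-up profile}. We have $u\in L^3([0,T)\times\R^3)$. As $t\uparrow T$, $u(t)$ converges weakly in $L^2$ to a function $u^*$, and $|u^*|^2dx\le\mu$.
\end{enumerate}
\end{theorem}

The bound \eqref{E:classical} just fails to make the nonlinearity integrable up to time $T$, so (3) uses the gain in \eqref{E:main}. Our second result extends \eqref{E:radial}, with the same exponent, to non-radial solutions with point singularities.

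\begin{theorem}\label{T:sharp}
In the setting of Theorem \ref{T:main}, suppose that
\begin{equation}\label{E:point}
\mu=\sum_{i=1}^Na_i\delta_{x_i}+f\,dx,\qquad 0\le f\le C_0\sum_{i=1}^N|x-x_i|^{-2}+f_0,
\end{equation}
with distinct points $x_i$, masses $a_i\ge0$, and $0\le f_0\in L^{3/2}(\R^3)$. Then there is $C=C(u)$ such that, for $t$ close to $T$,
$$
\int_t^T(T-s)\|\nabla u(s)\|_{L^2}^2\,ds\le C(T-t)^{2/3},\qquad
W_2(|u(t)|^2,\mu)\le C(T-t)^{1/3}.
$$
\end{theorem}

Both exponents are optimal, because the solution of \cite[Theorem 1.2]{MRS} has $\mu=M\delta_0$ and attains them. Hypothesis \eqref{E:point} allows concentration of mass at finitely many points, self-similar tails, and any further remainder in $L^3$.

We expect the exponent $2/3$ to hold for every solution, but we do not prove this, and we do not expect $1/8$ to be optimal. As in \cite{MRS}, our bounds on the gradient are averaged in time. A bound at every single time remains open.

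The key ingredient is a convex virial weight with \emph{small} gradient, whose Hessian is nevertheless close to the identity in two directions wherever the solution is dense. It is built in \S\ref{S:weight}. On a filament this weight gains nothing from the stress. The gain comes from the way the weight moves with the solution, and it shows that the mass travels much less than its kinetic energy would allow. Notation is fixed in \S\ref{S:notation}, and \S\ref{S:outline} lists the steps, which are carried out in \S\ref{S:1}--\ref{S:5}. Theorem \ref{T:main} is completed in \S\ref{S:conv}, and Theorem \ref{T:sharp} is proved in \S\ref{S:point}.

The closest earlier work is \cite{MRS} and \cite{Y}. The idea of defining a virial multiplier by a monotone projection of the mass is Yang's. His multiplier depends on one coordinate and has size comparable to $M$. We quote two of his lemmas and localize his argument in \S\ref{S:1}. Projections in the convex order, and their description by contractions, were studied in \cite{ACJ,GJ}. Lemma \ref{L:weight} applies that idea to a sum of three such constraints. The use of Monge--Amp\`ere potentials to test a conservation law follows Serre \cite{Se}. The principle that a divergence-free stress on a thin set must have low rank appears in \cite{ADHR}.

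\section{A convex weight that flattens a measure}\label{S:weight}

Fix $k\in\{1,2\}$, $\delta>0$, and a measure space $(\Omega,\mathbb P)$ of total mass $M>0$. Let $\mathcal H=L^2(\Omega;\R^3)$. Let $\mathbb L_1,\mathbb L_2,\mathbb L_3$ be the coordinate axes if $k=1$, and the coordinate planes if $k=2$. Denote by $\pi_\alpha$ the orthogonal projection onto $\mathbb L_\alpha$, and by $\gamma_\alpha$ the uniform measure of mass $M$ on the centered ball of radius $\delta$ in $\mathbb L_\alpha$.

Let $\mathcal C_\alpha$ be the set of $\mathbb L_\alpha$-valued $\Xi\in\mathcal H$ such that
$$
\int f(\Xi)\,d\mathbb P\le\int f\,d\gamma_\alpha\qquad\text{for all convex Lipschitz }f .
$$
This set is closed and convex, and its elements satisfy $|\Xi|\le\delta$. Hence $\mathcal C=\mathcal C_1+\mathcal C_2+\mathcal C_3$ is convex and weakly compact. Let $\Pi$ be the nearest point projection onto $\mathcal C$, and put
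$$
\mathcal G(X)=\max_{\Xi\in\mathcal C}\big(\la X,\Xi\ra-\tfrac12\|\Xi\|^2\big)=\tfrac12\|X\|^2-\tfrac12\|X-\Pi X\|^2 .
$$
As for any closed convex set, $\nabla\mathcal G=\Pi$, the map $\Pi$ is $1$-Lipschitz, and
\begin{equation}\label{E:firm}
\big\la \Pi X-\Pi X',\,(X-\Pi X)-(X'-\Pi X')\big\ra\ge0 .
\end{equation}

\begin{lemma}\label{L:weight}
Let $X\in\mathcal H$ and $\sigma=X_\#\mathbb P$. There is a convex $C^{1,1}$ function $\phi$ on $\R^3$ with the following properties.
\begin{enumerate}
\item[(i)] $\Pi X=\nabla\phi(X)$, $|\nabla\phi|\le3\delta$, and $0\le\nabla^2\phi\le\Id$.
\item[(ii)] $\mathcal G(X')-\mathcal G(X)\le\int(\phi(X')-\phi(X))\,d\mathbb P$ for all $X'\in\mathcal H$.
\item[(iii)] For $0<\lambda\le1$, let $Z_\lambda$ be the set where $\nabla\phi$ is differentiable and $\Id-\nabla^2\phi$ has at least $k$ eigenvalues $\ge\lambda$. Then, with $C$ absolute,
$$
\sigma(Z_\lambda\cap B_R(y))\le CM\Big(\frac R{\lambda\delta}\Big)^k\qquad\text{for all }y\in\R^3,\ R>0 .
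$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Xi=\Pi X=\sum_\alpha\Xi_\alpha$ with $\Xi_\alpha\in\mathcal C_\alpha$. Put $Y=X-\Xi$ and $\nu_\alpha=(\pi_\alpha Y)_\#\mathbb P$. Since $\Xi$ maximizes $\la Y,\cdot\ra$ over $\mathcal C$, each $\Xi_\alpha$ maximizes it over $\mathcal C_\alpha$.

By Brenier's theorem \cite{Br}, there is a convex function $f_\alpha$ on the open ball of radius $\delta$ in $\mathbb L_\alpha$ whose gradient pushes $\gamma_\alpha$ to $\nu_\alpha$. It is integrable, by the Poincar\'e inequality. Its Legendre transform $h_\alpha$ is convex and $\delta$-Lipschitz on $\mathbb L_\alpha$. Extend $f_\alpha$ to $\mathbb L_\alpha$ as the Legendre transform of $h_\alpha$. It is then an increasing limit of convex Lipschitz functions, so Fenchel's inequality gives
\begin{equation}\label{E:fenchel}
\la Y',\Xi'\ra\le\int h_\alpha(\pi_\alpha Y')\,d\mathbb P+\int f_\alpha\,d\gamma_\alpha
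\qquad(Y'\in\mathcal H,\ \Xi'\in\mathcal C_\alpha).
\end{equation}
Let $b(z)$ be the conditional mean of $\xi$ under $\gamma_\alpha$, given $\nabla f_\alpha(\xi)=z$. By Jensen's inequality $b(\pi_\alpha Y)\in\mathcal C_\alpha$, and this element gives equality in \eqref{E:fenchel} for $Y'=Y$. The maximizer $\Xi_\alpha$ therefore gives equality too, which forces $\Xi_\alpha\in\partial h_\alpha(\pi_\alpha Y)$ almost everywhere.

Set $h=\sum_\alpha h_\alpha\circ\pi_\alpha$ and
$$
\phi(x)=\min_y\big(h(y)+\tfrac12|x-y|^2\big),
$$
and let $G(x)$ be the minimizer. The standard properties of this envelope are that $G$ is $1$-Lipschitz, $\nabla\phi(x)=x-G(x)\in\partial h(G(x))$, and $0\le\nabla^2\phi\le\Id$. Since $X-Y\in\partial h(Y)$, we have $Y=G(X)$. This proves (i).

The equality case of \eqref{E:fenchel} gives
$$
\mathcal G(X)=\la Y,\Xi\ra+\tfrac12\|\Xi\|^2=\int\phi(X)\,d\mathbb P+\sum_\alpha\int f_\alpha\,d\gamma_\alpha .
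$$
For general $X'$, use $x\cdot\xi-\frac12|\xi|^2\le G(x)\cdot\xi+\frac12|x-G(x)|^2$ and \eqref{E:fenchel} with $Y'=G(X')$. This bounds $\mathcal G(X')$ by the same expression with $X'$ in place of $X$, and (ii) follows.

For (iii), fix $x\in Z_\lambda$. Let $U$ be the span of $k$ orthonormal eigenvectors of $\nabla G(x)=\Id-\nabla^2\phi(x)$ with eigenvalues $\ge\lambda$. By the Cauchy--Binet formula there is $\alpha$ such that $|\pi_\alpha v|\ge|v|/\sqrt3$ on $U$. So $\pi_\alpha\nabla G(x)$ maps $U$ onto $\mathbb L_\alpha$, with inverse of norm at most $\sqrt3/\lambda$. Put $y=G(x)$ and $z=\pi_\alpha y$. By Brouwer's theorem and the differentiability of $G$ at $x$, for each small $\zeta\in\mathbb L_\alpha$ there is $v\in U$ such that $y'=G(x+v)$ satisfies
$$
\pi_\alpha y'=z+\zeta,\qquad |v|\le C|\zeta|/\lambda,\qquad |y'-y|\le C|\zeta| .
$$
The last bound holds because $y'-y=\nabla G(x)v+o(|v|)$ and $\nabla G(x)v\in U$. Since $\nabla\phi(x+v)\in\partial h(y')$,
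$$
h(y')-h(y)-\nabla\phi(x)\cdot(y'-y)\le\big(\nabla\phi(x+v)-\nabla\phi(x)\big)\cdot(y'-y)\le C|\zeta|^2/\lambda .
$$
Write $\nabla\phi(x)=\sum_\beta\xi_\beta$ with $\xi_\beta\in\partial h_\beta(\pi_\beta y)$. The left side then splits into three nonnegative terms. Keeping one of them,
$$
0\le h_\alpha(z+\zeta)-h_\alpha(z)-\xi_\alpha\cdot\zeta\le C|\zeta|^2/\lambda .
$$
By convexity, $\partial h_\alpha(B_r(z))\subset B_{Cr/\lambda}(\xi_\alpha)$ for small $r$. Since $\nabla f_\alpha(\xi)=z'$ implies $\xi\in\partial h_\alpha(z')$, we obtain
$$
\nu_\alpha(B_r(z))\le\gamma_\alpha\big(B_{Cr/\lambda}(\xi_\alpha)\big)\le CM(r/\lambda\delta)^k .
$$
Thus $z$ lies in the set $\mathcal S_\alpha$ where the upper Lebesgue density of $\nu_\alpha$ is at most $CM(\lambda\delta)^{-k}$. On $\mathcal S_\alpha$, the measure $\nu_\alpha$ is bounded by this multiple of Lebesgue measure \cite[Lemma 2.13]{Ma}. Finally, $\nu_\alpha=(\pi_\alpha G)_\#\sigma$ and $G$ is $1$-Lipschitz. For any $y_0$ we conclude that
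$$
\sigma(Z_\lambda\cap B_R(y_0))\le\sum_\alpha\nu_\alpha\big(\mathcal S_\alpha\cap B_R(\pi_\alpha G(y_0))\big)\le CM(R/\lambda\delta)^k . \qedhere
$$
\end{proof}

\section{Notation}\label{S:notation}

\head{N 1.} The densities attached to a solution are
$$
\rho=|u|^2,\quad j=2\Im(\bar u\nabla u),\quad A=4\Re(\nabla\bar u\otimes\nabla u),\quad B=|u|^4 .
$$
The \emph{stress} is $S=A-B\Id$, and $D=\tr A+B$. The local conservation laws read
\begin{equation}\label{E:laws}
\partial_t\rho+\dv j=0,\qquad \partial_tj+\dv S=\nabla\Delta\rho .
\end{equation}
As matrices, $j\otimes j\le\rho A$ and $\nabla\rho\otimes\nabla\rho\le\rho A$. Conservation of energy gives
\begin{equation}\label{E:energy}
\int\tr S=8E-\int B,\qquad \int D=8E+3\int B .
\end{equation}
We write $P:A=\tr(PA)$ and $E_+=\max(E,0)$.

\head{N 2.} For a compact time interval $I$, let $cI$ be the concentric interval of length $c|I|$. Define
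$$
K(I)=|I|\int_I\!\int D\,dx\,dt,\qquad w(I)=\sup_{t,t'\in I}W_2(\rho(t),\rho(t')).
$$
The continuity equation gives $w(I)^2\le K(I)$; see \cite[Theorem 8.3.1]{AGS}. The \emph{time cutoff} $\omega$ is smooth, is supported in the interior of $I$, and equals $1$ on $\frac12I$. It satisfies $0\le\omega\le1$ and $|I||\omega'|+|I|^2|\omega''|\le C$.

\head{N 3.} Fix a radial $\psi\in C_c^\infty(B_1)$ with $\psi\ge0$ such that $g=\psi^2$ has integral $1$. Write $A^g=A*g$, and likewise $B^g$, $S^g$. Fix also a radial $\tilde\psi\in C_c^\infty(B_2)$ with $0\le\tilde\psi\le1$ and $\tilde\psi=1$ on $B_1$. The \emph{local mass} and \emph{local energy} at $y$ are
$$
m(t,y)=\int\tilde\psi(x-y)^2\rho\,dx,\qquad \kappa(t,y)=\int_{B_2(y)}(D+\rho)\,dx .
$$
Note that $m\le\kappa$ and $|\partial_tm|\le C\sqrt{m\kappa}$.

\head{N 4.} Let $\Gamma_0=c\la x\ra^{-7}$ have integral $1$, and let $\Gamma=\Gamma_0*g$. Then $\Gamma$ and $\Gamma_0*\tilde\psi^2$ are comparable to $\Gamma_0$, and $|\nabla^n\Gamma_0|+|\nabla^n\Gamma|\le C_n\Gamma_0$.

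\head{N 5.} For a symmetric matrix field $P(t,y)$, set
$$
F_P(t)=\int\Big(\tfrac{77}{80}P:A^g+(1-\tr P)B^g\Big)dy .
$$
By \eqref{E:energy},
\begin{equation}\label{E:F}
\int(\Id-P):S^g+\tfrac3{80}\int P:A^g=8E-F_P .
\end{equation}

\head{N 6.} Throughout, $0<\epsilon\le\epsilon_*$ for a small absolute constant $\epsilon_*$, and $\eta=\epsilon^{5/2}$. Constants $C$ are absolute unless we say otherwise. Passing from $u$ to $u_\ell$ multiplies $M$ by $\ell^{-1}$, $E$ by $\ell$, $|I|$ by $\ell^{-2}$, and both $K$ and $w^2$ by $\ell^{-3}$.

\section{Outline}\label{S:outline}

In Steps 1--5, $u$ is a nonzero Schwartz solution on a compact interval. Such solutions approximate any $H^1$ solution in $C_tH^1_x$, by continuous dependence and persistence of regularity and decay \cite{Caz}.

\head{Step 1. A directional virial inequality where the mass is small.} If $m$ is small, then $\frac98A^g(e,e)\ge B^g$ on average in time, for each unit vector $e$, up to small errors. This is \S\ref{S:1}.

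\head{Step 2. From directions to matrices.} If $\tr P\le1-\beta$ wherever $m\ge\eta$, then $F_P\ge\beta\int B$ on average, up to similar errors. This is \S\ref{S:2}.

\head{Step 3. The virial inequality for the flattening weight.} We apply Lemma \ref{L:weight} to a mollification of $\rho(t)$. The resulting virial inequality contains $F_P$ and an additional term with a good sign, which measures the motion of the mass. This is \S\ref{S:3}.

\head{Step 4. Two inequalities between $K$ and $w$.} The choice $k=2$ gives, roughly,
$$
w^2\lesssim\epsilon K+\epsilon^{-10/3}|I|^{2/3},
$$
and the choice $k=1$ gives, roughly, $K\lesssim w$. This is \S\ref{S:4}.

\head{Step 5. Absorption.} Taking $\epsilon\sim|I|^{1/8}$, we obtain $K+w\lesssim|I|^{1/8}$. This is \S\ref{S:5}.

\smallskip
Under \eqref{E:point}, the inequality $K\lesssim w$ improves to a quadratic one. A fixed $\epsilon$ then suffices, and this yields Theorem \ref{T:sharp}.

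\section{Step 1. A directional virial inequality where the mass is small}\label{S:1}

We use the following facts from \cite[Lemma 2.1 and its proof, Lemma 2.3]{Y}. Let $n\ge0$ be a nonzero Schwartz function on $\R$ with $\sqrt n\in H^1$, and let $\mathcal N(z)=\int_{-\infty}^zn$. For $c>0$, let $V_c$ be the point of $\{V\in\mathcal N/c+L^2:V'\le1\}$ nearest to $\mathcal N/c$ in $L^2$.
\begin{enumerate}
\item[(Y1)] $V_c$ is Lipschitz and $0\le V_c\le c^{-1}\int n$. Moreover $V_c(z)=\mathcal N(z)/c$ at every $z$ such that $2r^{-2}\int_0^r(r-s)n(z\pm s)\,ds\le c$ for all $r>0$ and both signs.
\item[(Y2)] Let $\Lambda=\log(c_1/c_0)>1$ and $V=\Lambda^{-1}\int_{c_0}^{c_1}V_c\,dc/c$. Then $V'$ is Lipschitz, $0\le V'\le1$, $V'=1$ on $\{n\ge c_1\}$, and
$$
\Big|\int V''n'\Big|\le\frac C\Lambda\int|(\sqrt n)'|^2 .
$$
\end{enumerate}
For $n=0$ we put $V_c=0$.

\begin{lemma}\label{L:direction}
Fix $y\in\R^3$ and a unit vector $e$. On the set of times where $m(t,y)<\epsilon^2$, there is a locally Lipschitz function $\mathcal M(t)$ such that $|\mathcal M|\le C\epsilon^{-1}m^{3/2}\kappa^{1/2}$ and, almost everywhere,
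$$
\mathcal M'\le\tfrac98A^g(e,e)-B^g+C\epsilon\kappa+Cm .
$$
All densities here are evaluated at $(t,y)$.
\end{lemma}

\begin{proof}
Take $y=0$ and write $z=x\cdot e$. Let $n(t,z)$ and $J(t,z)$ be the integrals of $g\rho$ and $g\,j\cdot e$ over the plane $x\cdot e=z$. They are supported in $|z|\le1$, and $\int n\le m$. Put $a=A^g(e,e)$. Since $\sqrt n$ is the $L^2$ norm of $\psi u$ on that plane,
\begin{equation}\label{E:fisher}
\int|(\sqrt n)'|^2dz\le\|\partial_e(\psi u)\|_{L^2}^2\le a+Cm .
\end{equation}
Define $V$ by (Y2), with $c_1=\epsilon$ and with $\Lambda$ a large absolute constant. For $\epsilon_*$ small we have $m<c_0/2$. Set $\mathcal M=\int VJ\,dz$. Since $0\le V\le Cm/\epsilon\le C\epsilon$, the bound on $|\mathcal M|$ holds.

\emph{Dependence of $V$ on time.} Let $c_0\le c\le c_1$. By (Y1), $V_c=\mathcal N/c$ for $|z|\ge2$. Let $\tilde V_c$ and $\tilde{\mathcal N}$ correspond to a second time. Consider the function that equals $\tilde V_c$ for $z\le2$, equals $\mathcal N/c$ for $z\ge3$, and is affine in between. Its slope is at most $1$, so it is a competitor for $V_c$. Hence $\la\mathcal N/c-V_c,\tilde V_c-V_c\ra\le0$ in $L^2(-2,2)$. Exchanging the two times and adding,
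\begin{equation}\label{E:mono}
c\|V_c-\tilde V_c\|^2\le\la\mathcal N-\tilde{\mathcal N},V_c-\tilde V_c\ra\qquad\text{in }L^2(-2,2).
\end{equation}
Thus $V$ is locally Lipschitz in time with values in $L^2(-2,2)$. By \eqref{E:laws},
$$
\partial_t\mathcal N=-J+Q,\qquad Q(z)=\int_{x\cdot e<z}\nabla g\cdot j\,dx,\qquad |Q|\le C\sqrt{m\kappa}.
$$
If $\Delta_s$ denotes a difference quotient in time, then \eqref{E:mono} gives
$$
\la\Delta_sV_c,Q-\Delta_s\mathcal N\ra\le\la\Delta_sV_c,Q\ra-c\|\Delta_sV_c\|^2\le\|Q\|^2/4c .
$$
Averaging in $c$ and letting $s\to0$, we get for almost every $t$
\begin{equation}\label{E:Vt}
\la\partial_tV,J\ra\le Cm\kappa/\epsilon\le C\epsilon\kappa .
\end{equation}

\emph{The momentum equation.} Regard $V$ as a function of $x$. By \eqref{E:laws},
$$
\mathcal M'=\la\partial_tV,J\ra+\int\nabla(Vg)\cdot Se+\int\Delta(Vg)\,\partial_e\rho .
$$
After an integration by parts in $z$, the last term equals
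$$
\int V''n'\,dz+\int V'(3\partial_eg\,\partial_e\rho+\rho\,\partial_e^2g)+\int V\Delta g\,\partial_e\rho .
$$
Use (Y2), \eqref{E:fisher} and $|\nabla g|\le C\psi$. This sum is at most
$$
C\Lambda^{-1}(a+Cm)+C\sqrt{ma}+Cm+C\epsilon\kappa\le\tfrac18a+Cm+C\epsilon\kappa,
$$
once $\Lambda$ is fixed large enough. For the stress term, (Y2) gives
$$
\int\nabla(Vg)\cdot Se\le\int V'g\big(A(e,e)-B\big)+C\epsilon\kappa\le a-B^g+\int_{\{n<\epsilon\}}gB+C\epsilon\kappa .
$$

\emph{Planes of small mass.} Let $\tilde n(z)$ be the integral of $\tilde\psi^2\rho$ over the plane $x\cdot e=z$. Apply the planar inequality $\|f\|_{L^2}\le C\|\nabla f\|_{L^1}$ to $f=\psi|u|^2$. This gives
$$
\int_{x\cdot e=z}gB\le Cn(z)\int_{\{x\cdot e=z\}\cap B_1}|\nabla u|^2+C\tilde n(z)^2 .
$$
Also $\int\tilde n^2\le m\int|\tilde n'|\le Cm\kappa$. Hence $\int_{\{n<\epsilon\}}gB\le C\epsilon\kappa$. Together with \eqref{E:Vt}, these bounds prove the lemma.
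\end{proof}

\section{Step 2. From directions to matrices}\label{S:2}

\begin{proposition}\label{P:matrix}
Let $P(t,y)$ be a continuous symmetric matrix field on $I\times\R^3$, Lipschitz in $t$ for each $y$, with $0\le P\le\frac{11}{10}\Id$. Let $\beta\le\frac1{28}$, and suppose that $\tr P\le1-\beta$ wherever $m\ge\eta$. Then
$$
\int\omega F_P\,dt\ge\beta\int\omega\int B\,dx\,dt-\mathcal E,
$$
where
$$
\mathcal E=C\epsilon\int_I\!\int D+CM|I|+C\int_I\!\int\Big(\epsilon\,m|\partial_tP|^2+\epsilon^{-3}|\omega'|^2\min(m,\eta)^3\Big)dy\,dt .
$$
\end{proposition}

\begin{proof}
Let $\chi=\chi_0(m/\eta)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on $[0,1]$, and $\chi_0=0$ on $[2,\infty)$. Fix $y$. Let $p_i(t,\xi)$ be the Gaussian density on $\R^3$ whose mean is the $i$th column of $P(t,y)$ and whose covariance is $\epsilon\Id$. With $p=p_1+p_2+p_3$,
$$
\int p\,\xi\otimes\xi\,d\xi=P^2+3\epsilon\Id,\qquad \int|\partial_tp||\xi|^2d\xi\le C\epsilon^{-1/2}|\partial_tP| .
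$$
For each $\xi\ne0$, apply Lemma \ref{L:direction} with $e=\xi/|\xi|$. Multiply by $\omega\chi p|\xi|^2$, which is supported where $m\le2\eta<\epsilon^2$. Integrate by parts in $t$, insert the bound on $|\mathcal M|$, and integrate in $\xi$. The result is
\begin{align*}
\int\omega\Big(\tfrac98P^2:A^g-\chi\tr(P^2)B^g\Big)dt
&\ge-C\int_I(\epsilon\kappa+m)\,dt\\
&\quad-\frac C\epsilon\int_{I\cap\{m\le2\eta\}}\big(|\omega'|+|\partial_t\chi|+\epsilon^{-1/2}|\partial_tP|\big)m^{3/2}\kappa^{1/2}dt .
\end{align*}
We have $|\partial_t\chi|\le C\sqrt{m\kappa}/\eta$, and $m\le2\epsilon^{5/2}$ on the domain of the last integral. Its three terms, including the factor $\epsilon^{-1}$, are therefore bounded by constant multiples of
$$
\epsilon\kappa+\epsilon^{-3}|\omega'|^2\min(m,\eta)^3,\qquad \epsilon\kappa,\qquad \epsilon\kappa+\epsilon m|\partial_tP|^2,
$$
respectively. Integrating in $y$, we obtain
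$$
\iint\omega\Big(\tfrac98P^2:A^g-\chi\tr(P^2)B^g\Big)\ge-\mathcal E .
$$
Now $\frac{77}{80}P\ge\frac78P^2=\frac79\cdot\frac98P^2$, and $\tr(P^2)\ge\frac13(\tr P)^2$. So
$$
\int\omega F_P\ge\iint\omega\Big(\tfrac7{27}\chi(\tr P)^2+1-\tr P\Big)B^g-\mathcal E .
$$
Since $\frac7{27}s^2+1-s\ge\frac1{28}$ for all real $s$, the bracket is at least $\frac1{28}\chi+(1-\chi)(1-\tr P)\ge\beta$.
\end{proof}

\section{Step 3. The virial inequality for the flattening weight}\label{S:3}

Let $\sigma=\rho*\Gamma$ and $v=(j*\Gamma)/\sigma$. Because $u$ is Schwartz, $\sigma$ is comparable to $\la x\ra^{-7}$, and $v$ is smooth and bounded with bounded derivatives. The constants in these two statements depend on $u$ and will not enter any estimate. By Cauchy--Schwarz,
\begin{equation}\label{E:CS}
\sigma\,v\otimes v\le A*\Gamma .
\end{equation}
Fix $t_0\in I$ and take $(\Omega,\mathbb P)=(\R^3,\sigma(t_0)dx)$. Let $X_t$ be the flow of $v$ with $X_{t_0}(x)=x$. It is a $C^2$ curve in $\mathcal H$, and $(X_t)_\#\mathbb P=\sigma(t)dx$. Let $\phi_t$ be given by Lemma \ref{L:weight} for $X_t$, and put
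$$
\Xi_t=\Pi X_t,\quad Y_t=X_t-\Xi_t,\quad \Phi(t)=\mathcal G(X_t),\quad P=(\Id-\nabla^2\phi_t)*\Gamma_0 .
$$
The curves $\Xi_t$ and $Y_t$ are Lipschitz in $\mathcal H$, and $0\le P\le\Id$.

\begin{lemma}\label{L:virial}
The function $\Phi$ is $C^{1,1}$, and for almost every $t$,
\begin{equation}\label{E:virial}
\Phi''+\tfrac3{80}\|\dot Y\|^2\le8E-F_P+CM .
\end{equation}
Moreover, $|\Phi(t)-\Phi(t')|\le3\delta\sqrt M\,w(I)$ for $t,t'\in I$.
\end{lemma}

\begin{proof}
We have $\Phi'=\la\Xi,\dot X\ra$, which is Lipschitz. Put
$$
\mathcal T=\int\nabla^2\phi_t:(S*\Gamma)-\int\Delta\phi_t\,\Delta\sigma\le\int(\Id-P):S^g+CM .
$$
By Lemma \ref{L:weight}(ii), the function $t'\mapsto\Phi(t)+\int\phi_t\,(\sigma(t')-\sigma(t))$ touches $\Phi$ from above at $t'=t$. By \eqref{E:laws}, its second derivative there is $\mathcal T$. Hence
\begin{equation}\label{E:first}
\Phi''\le\mathcal T .
\end{equation}

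For a second bound, write $\Phi''=\la\dot\Xi,\dot X\ra+\la\Xi,\ddot X\ra$. By \eqref{E:firm}, $\la\dot\Xi,\dot Y\ra\ge0$, so
$$
\la\dot\Xi,\dot X\ra=\|\dot X\|^2-\la\dot Y,\dot X\ra\le\int|v|^2\sigma-\|\dot Y\|^2 .
$$
By \eqref{E:laws}, $\sigma(\partial_tv+v\cdot\nabla v)=-\dv(S*\Gamma-\sigma v\otimes v)+\nabla\Delta\sigma$. Since $\Xi=\nabla\phi_t(X)$, this gives
$$
\la\Xi,\ddot X\ra=\mathcal T-\int\nabla^2\phi_t:\sigma v\otimes v .
$$
Adding the two, and using \eqref{E:CS} with $\Id-\nabla^2\phi_t\ge0$,
\begin{equation}\label{E:second}
\Phi''+\|\dot Y\|^2\le\mathcal T+\int P:A^g .
\end{equation}
Take $\frac{77}{80}$ of \eqref{E:first} and $\frac3{80}$ of \eqref{E:second}. With \eqref{E:F}, this is \eqref{E:virial}.

Finally, $\Phi(t')-\Phi(t)\le\int\phi_t\,(\sigma(t')-\sigma(t))\le3\delta\sqrt M\,W_2(\sigma(t),\sigma(t'))$, and convolution does not increase $W_2$.
\end{proof}

\begin{lemma}\label{L:P}
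The field $P$ is continuous, is Lipschitz in $t$ for each $y$, and satisfies $\int m|\partial_tP|^2dy\le C\int D\,dx$ for almost every $t$. If $\delta^k=M\epsilon^{-5}$, then
$$
\tr P\le k-1+C\epsilon\qquad\text{wherever }m\ge\eta .
$$
\end{lemma}

\begin{proof}
Both $\Pi$ and $\nabla\phi_{t'}$ are $1$-Lipschitz, so
$$
\|\nabla\phi_t-\nabla\phi_{t'}\|_{L^2(\sigma(t))}\le\|\Xi_t-\Xi_{t'}\|+\|\nabla\phi_{t'}(X_{t'})-\nabla\phi_{t'}(X_t)\|\le2\|X_t-X_{t'}\| .
$$
Moving one derivative onto $\Gamma_0$, we also have
$$
|P(t,\cdot)-P(t',\cdot)|^2\le C|\nabla\phi_t-\nabla\phi_{t'}|^2*\Gamma_0 .
$$
As $\sigma$ is comparable to $\Gamma_0$, the field $P$ is Lipschitz in $t$, locally uniformly in $y$. It is also Lipschitz in $y$. Since $m*\Gamma_0\le C\sigma$, Fatou's lemma and \eqref{E:CS} give
$$
\int m|\partial_tP|^2dy\le C\|\dot X\|^2\le C\int D .
$$

Suppose that $m(t,y)\ge\eta$. Then $\sigma(t,x)\ge c\eta\,\Gamma_0(x-y)$ for all $x$. Take $R=\epsilon^{-1/4}$. By Lemma \ref{L:weight}(iii),
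$$
\int_{Z_\lambda}\Gamma_0(x-y)\,dx\le\frac{CMR^k}{\eta\lambda^k\delta^k}+CR^{-4}\le C\frac{\epsilon^2}{\lambda^2}+C\epsilon .
$$
Let $\lambda_k(x)$ be the $k$th largest eigenvalue of $\Id-\nabla^2\phi_t(x)$. The trace of this matrix is at most $k-1+3\lambda_k$, and
$$
\int\lambda_k(x)\Gamma_0(x-y)\,dx\le\epsilon+\int_\epsilon^1\Big(C\frac{\epsilon^2}{\lambda^2}+C\epsilon\Big)d\lambda\le C\epsilon . \qedhere
$$
\end{proof}

\section{Step 4. Two inequalities between $K$ and $w$}\label{S:4}

\begin{proposition}\label{P:two}
Let $|I|\le1$ and $0<\vartheta<1$. There is $C_\vartheta$, depending only on $\vartheta$ and on upper bounds for $M$ and $E$, such that for all $0<\epsilon\le\epsilon_*$,
\begin{align}
w(\tfrac12I)^2&\le C\epsilon K(I)+\vartheta w(I)^2+C_\vartheta\,\epsilon^{-10/3}|I|^{2/3},\label{E:w}\\
K(\tfrac12I)&\le\vartheta K(I)+C_\vartheta\big(w(I)+|I|\big).\label{E:K}
\end{align}
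\end{proposition}

\begin{proof}
We first work on an interval of length $\tau\ge1$, and rescale afterwards. Take $\delta^k=M\epsilon^{-5}$. By Lemma \ref{L:P}, Proposition \ref{P:matrix} applies with $\beta=-C\epsilon$ if $k=2$, and with $\beta=\frac1{28}$ if $k=1$. Since $|\omega'|\le C$ and $\min(m,\eta)^3\le\epsilon^5m$, its error satisfies
$$
\mathcal E\le C\epsilon\int_I\!\int D+CM\tau .
$$
Integrate \eqref{E:virial} against $\tau\omega$. Because $\int\omega''=0$, we have $\tau|\int\omega\Phi''|\le C\delta\sqrt M\,w(I)$. Hence
\begin{equation}\label{E:both}
\tau\int\omega\Big(\tfrac3{80}\|\dot Y\|^2+\beta\int B\Big)dt\le C\mathcal R,
\end{equation}
where $\mathcal R=\tau^2(E_++M)+\epsilon K(I)+\delta\sqrt M\,w(I)$.

Let $k=2$. The term containing $\beta$ can be absorbed in $\mathcal R$. We have $W_2(\rho,\sigma)\le C\sqrt M$ and $\|\Xi\|\le3\delta\sqrt M$. So, for $t,t'\in\frac12I$,
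$$
W_2(\rho(t),\rho(t'))\le C\sqrt M+\|X_t-X_{t'}\|\le C\sqrt M(1+\delta)+\int_{I/2}\|\dot Y\|\,ds .
$$
Thus $w(\frac12I)^2\le CM\delta^2+C\mathcal R$. For $k=1$, \eqref{E:both} and \eqref{E:energy} give $K(\frac12I)\le C\mathcal R$.

Now let $\tau=|I|\le1$, and apply these two bounds to $u_\ell$, where $\ell^2\le\tau$. By N 6, they hold for $u$ with
$$
\mathcal R=\tau^2(E_++M\ell^{-2})+\epsilon K(I)+\delta\sqrt M\,w(I),
$$
where now $\delta^2=M\ell\epsilon^{-5}$ if $k=2$, and $\delta=M\epsilon^{-5}$ if $k=1$.

For $k=2$, choose $\ell=\epsilon^{5/3}\tau^{2/3}$. Then $\ell\epsilon^{-5}=\tau^2\ell^{-2}=\epsilon^{-10/3}\tau^{2/3}$, and Young's inequality gives \eqref{E:w}. For $k=1$, choose $\ell=\tau^{1/2}$ and let $\epsilon$ be a small multiple of $\vartheta$. This gives \eqref{E:K}.
\end{proof}

Combine \eqref{E:w} with $w(I)^2\le K(I)$, and take $\epsilon$ small in terms of $\vartheta$. After renaming $\vartheta$, we obtain
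\begin{equation}\label{E:slow}
w(\tfrac12I)^2\le\vartheta K(I)+C_\vartheta|I|^{2/3}\qquad(|I|\le1).
\end{equation}
This extends to $H^1$ solutions. Indeed, along approximating Schwartz solutions of the same mass, $K$ converges and $w$ is lower semicontinuous.

\section{Step 5. Absorption}\label{S:5}

\begin{proposition}\label{P:apriori}
If $|I|\le\frac12$ and $u\in C(2I;H^1)$ solves \eqref{E:NLS}, then
$$
K(I)+w(I)\le C(M,E)\,|I|^{1/8}.
$$
\end{proposition}

\begin{proof}
By approximation we may assume that $u$ is Schwartz. Let $\mathcal I$ be the family of intervals $I'$ with $2I'\subset2I$, and put
$$
\mathbf K=\sup_{I'\in\mathcal I}\frac{K(I')}{|I'|^{1/8}},\qquad
\mathbf w=\sup_{I'\in\mathcal I}\frac{w(I')}{|I'|^{1/8}} .
$$
Both are finite, since $w(I')^2\le K(I')\le C_u|I'|^2$. Split $I'\in\mathcal I$ into four equal intervals $I_i$. Then $2I_i\in\mathcal I$, $K(I')=4\sum K(I_i)$, and $w(I')\le\sum w(I_i)$. Apply Proposition \ref{P:two} on each $2I_i$, with $\epsilon=\epsilon_*|2I_i|^{1/8}$. Since $\frac23-\frac{10}3\cdot\frac18=\frac14$, we get
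$$
\mathbf w^2\le C\mathbf K+C\vartheta\mathbf w^2+C_\vartheta,\qquad
\mathbf K\le C\vartheta\mathbf K+C_\vartheta(\mathbf w+1).
$$
Fix $\vartheta$ so that $C\vartheta\le\frac12$. With constants depending on $M$ and $E$, we then have $\mathbf K\lesssim\mathbf w+1$ and $\mathbf w^2\lesssim\mathbf w+1$. This bounds both quantities.
\end{proof}

\section{Convergence at the blow-up time}\label{S:conv}

We now prove Theorem \ref{T:main}. Put
$$
\tau_n=2^{-n},\qquad I_n=[T-2\tau_n,\,T-\tau_n].
$$
If $I_n$ meets $[T-\frac13\min(T,1),T)$, then $|I_n|\le\frac12$ and $2I_n\subset[0,T)$. Proposition \ref{P:apriori} gives
\begin{equation}\label{E:dyadic}
K(I_n)+w(I_n)\le C(M,E)\,\tau_n^{1/8}.
\end{equation}
Summing in $n$ proves \eqref{E:main}, and the bound on the lower limit follows. For $q\le2$, H\"older's inequality gives $\int_{I_n}\|\nabla u\|_{L^2}^q\lesssim\tau_n^{1-15q/16}$. This completes (1).

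The numbers $w(I_n)$ are summable. Gluing optimal couplings between the measures $\rho(T-\tau_n)$ produces a limit $\mu$ of mass $M$ such that
\begin{equation}\label{E:tail}
W_2(\rho(t),\mu)\le\sum_{i\ge n}w(I_i)\qquad(t\in I_n).
\end{equation}
With \eqref{E:dyadic}, this proves (2).

For (3), note that $\|u\|_{L^3}^3\le\|u\|_{L^2}\|u\|_{L^4}^2$ and $\|u\|_{L^4}^4=2\|\nabla u\|_{L^2}^2-4E$. By (1) with $q=1$, we get $u\in L^3([0,T)\times\R^3)$. Since $L^1\subset H^{-2}$, the equation gives $\partial_tu\in L^1([0,T);H^{-2})$. So $u(t)$ converges in $H^{-2}$. Being bounded in $L^2$, it converges weakly in $L^2$. The inequality $|u^*|^2dx\le\mu$ is weak lower semicontinuity.

\section{The optimal rate for point singularities}\label{S:point}

Assume \eqref{E:point}. In this section, constants with a subscript may also depend on $u$. For an interval $I\subset[0,T)$, put
$$
W(I)=|I|^{1/3}+\sup_{t\in I}W_2(\rho(t),\mu).
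$$
By Theorem \ref{T:main}, $W(I)\to0$ as $I$ approaches $T$. The next lemma replaces \eqref{E:K}.

\begin{lemma}\label{L:quadratic}
For each $0<\epsilon\le\epsilon_*$, if $W(I)$ is small enough, then
$$
K(\tfrac12I)\le C\epsilon K(I)+C_\epsilon W(I)^2 .
$$
\end{lemma}

\begin{proof}
Define $\ell$ by $\ell^3=LW(I)^2$, where $L\ge1$ will be chosen large in terms of $\epsilon$. Replace $u$ by $u_\ell$, and let $\tau$ be the length of the rescaled interval. Hypothesis \eqref{E:point} persists, with the same $C_0$ and the same $\|f_0\|_{L^{3/2}}$. Now $W_2(\rho(t),\mu)^2\le1/L$ on $I$. As $\ell\to0$, the points $x_i$ move far apart, and $\|f_0*\tilde\psi^2\|_{L^\infty}\to0$ by H\"older's inequality.

\emph{The local mass.} Let $\pi$ be an optimal coupling of $\rho(t)$ and $\mu$. Then
$$
m(t,y)\le2(\mu*\tilde\psi^2)(y)+2d(y),\qquad d(y)=\int|\tilde\psi(x-y)-\tilde\psi(x'-y)|^2d\pi,
$$
and $\|d\|_{L^\infty}+\|d\|_{L^1}\le C/L$. At distance at least $4$ from all the $x_i$,
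$$
(\mu*\tilde\psi^2)(y)\le CC_0\sum_i|y-x_i|^{-2}+(f_0*\tilde\psi^2)(y).
$$
Also $\|f_0*\tilde\psi^2\|_{L^3}\le C\|f_0\|_{L^{3/2}}$. So we can fix $L$ and $R\ge4$, depending on $\epsilon$ and $u$, such that for small $\ell$ and all $t\in I$,
\begin{equation}\label{E:light}
m(t,y)\le\eta/2\ \text{ outside }\bigcup_iB_R(x_i),\qquad \int\min(m,\eta)^3dy\le C_\epsilon .
\end{equation}

\emph{The weight.} Choose a smooth nonincreasing $\zeta$ that equals $1$ on $[0,1]$, vanishes for large arguments, and satisfies $|r\zeta'(r)|\le\frac1{10}$. Let $\phi$ be a bounded function with
$$
\nabla\phi(x)=\sum_i\zeta(|x-x_i|/R)(x-x_i).
$$
For small $\ell$ the summands have disjoint supports. Then $P=\Id-\nabla^2\phi$ satisfies $0\le P\le\frac{11}{10}\Id$, and it vanishes on each $B_R(x_i)$.

By \eqref{E:light}, Proposition \ref{P:matrix} applies with $\beta=\frac1{28}$ and $\partial_tP=0$. Although $u$ is only in $H^1$, the margin in \eqref{E:light} lets us apply the proposition to approximating Schwartz solutions and pass to the limit. Its error satisfies
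$$
\tau\mathcal E\le C\epsilon K(I)+CM\tau^2+C_\epsilon .
$$
Put $\bar\phi=\phi*g$. By \eqref{E:laws} and \eqref{E:F},
$$
\frac{d^2}{dt^2}\int\bar\phi\,\rho=\int(\Id-P):S^g-\int\rho\,\Delta^2\bar\phi\le8E-F_P+CM .
$$
The gradient of $\bar\phi$ vanishes at each $x_i$. It is bounded by $CR$ and supported in $\bigcup B_{CR}(x_i)$. So \eqref{E:point} gives $\|\nabla\bar\phi\|_{L^2(\mu)}\le C_\epsilon$. By Taylor's formula,
$$
\Big|\int\bar\phi\,\rho(t)-\int\bar\phi\,d\mu\Big|\le\|\nabla\bar\phi\|_{L^2(\mu)}W_2(\rho(t),\mu)+W_2(\rho(t),\mu)^2\le C_\epsilon .
$$
Integrate the virial inequality against $\tau\omega$, and use $\int\omega''=0$ and \eqref{E:energy}. We obtain
$$
K(\tfrac12I)\le C\epsilon K(I)+C\tau^2(E_++M)+C_\epsilon .
$$
In the original variables this reads
$$
K(\tfrac12I)\le C\epsilon K(I)+C|I|^2(E_++M\ell^{-2})+C_\epsilon\ell^3 .
$$
Since $\ell\ge|I|^{2/9}$ and $W(I)^2\ge|I|^{2/3}$, the last two terms are at most $C_\epsilon W(I)^2$.
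\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
Let $\epsilon$ be a small absolute constant, fixed below. Take $n_0$ so large that \eqref{E:dyadic} holds, and Lemma \ref{L:quadratic} applies to $2I_n$, for all $n\ge n_0$. For $0<\alpha\le1$, put
$$
b_n=\tau_n^{2/3}+\alpha\tau_n^{1/8},\qquad \mathbf K_\alpha=\sup_{n\ge n_0}\frac{K(I_n)}{b_n}.
$$
This supremum is finite by \eqref{E:dyadic}. Since $2I_n\subset I_{n-1}\cup I_n\cup I_{n+1}$, we have $K(2I_n)\le C\mathbf K_\alpha b_n$ for $n>n_0$. By \eqref{E:slow},
$$
w(I_n)^2\le(C\vartheta\mathbf K_\alpha+C_\vartheta)\,b_n\qquad(n>n_0).
$$
The sequence $b_n$ decays geometrically, uniformly in $\alpha$. So \eqref{E:tail} gives
$$
W(2I_n)^2\le(C\vartheta\mathbf K_\alpha+C_\vartheta)\,b_n\qquad(n\ge n_0+2).
$$
For these $n$, Lemma \ref{L:quadratic} yields
$$
K(I_n)\le\big(C\epsilon\mathbf K_\alpha+C_\epsilon(C\vartheta\mathbf K_\alpha+C_\vartheta)\big)b_n .
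$$
Fix $\epsilon$ so that $C\epsilon\le\frac14$, and then $\vartheta$ so that $CC_\epsilon\vartheta\le\frac14$. The ratios $K(I_n)/b_n$ for $n=n_0$ and $n=n_0+1$ are bounded independently of $\alpha$. Therefore $\mathbf K_\alpha$ is bounded independently of $\alpha$.

Letting $\alpha\to0$ gives $K(I_n)\lesssim\tau_n^{2/3}$, and then $w(I_n)\lesssim\tau_n^{1/3}$ by \eqref{E:slow}. Summing in $n$ and using \eqref{E:tail}, we obtain both conclusions.
\end{proof}

\begin{thebibliography}{00}

\bibitem{ACJ} A. Alfonsi, J. Corbetta and B. Jourdain, \emph{Sampling of probability measures in the convex order by Wasserstein projection}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020), 1706--1729.

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

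\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{DS} R. Donninger and B. Sch\"orkhuber, \emph{Self-similar blowup for the cubic Schr\"odinger equation}, arXiv preprint, 2024.

\bibitem{FGW} G. Fibich, N. Gavish and X.-P. Wang, \emph{Singular ring solutions of critical and supercritical nonlinear Schr\"odinger equations}, Phys. D 231 (2007), 55--86.

\bibitem{G} R. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem{GJ} N. Gozlan and N. Juillet, \emph{On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. 120 (2020), 434--463.

\bibitem{HPR} J. Holmer, G. Perelman and S. Roudenko, \emph{A solution to the focusing 3d NLS that blows up on a contracting sphere}, Trans. Amer. Math. Soc. 367 (2015), 3847--3872.

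\bibitem{HR1} J. Holmer and S. Roudenko, \emph{On blow-up solutions to the 3D cubic nonlinear Schr\"odinger equation}, Appl. Math. Res. Express (2007), abm004.

\bibitem{HR2} J. Holmer and S. Roudenko, \emph{A class of solutions to the 3d cubic nonlinear Schr\"odinger equation that blow-up on a circle}, arXiv preprint, 2010; Appl. Math. Res. Express (2011).

\bibitem{LY} B. Liu and B. Yang, \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem{Me} F. Merle, \emph{Limit of the solution of a nonlinear Schr\"odinger equation at blow-up time}, J. Funct. Anal. 84 (1989), 201--214.

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{On collapsing ring blow up solutions to the mass supercritical NLS}, Duke Math. J. 163 (2014), 369--431; arXiv:1202.5218.

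\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations 92 (1991), 317--330.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Y} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\bibitem{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Soviet Physics JETP 35 (1972), 908--914.

\bibitem{Zw} I. Zwiers, \emph{Standing ring blowup solutions for cubic NLS}, arXiv:1002.1267.

\end{thebibliography}
\end{document}
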